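\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}
\title{\scshape Composites beyond laminates in conductivity and plane elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that hierarchical laminates do not produce all effective conductivities in dimension three or higher. Fifteen conductors of arbitrarily low contrast can be arranged into an isotropic periodic composite that cannot be approximated by laminates of the same materials, in any proportions. In plane elasticity, and in conductivity from dimension six on, we find examples that persist when the laminates may use all rotations of the phases. The proofs use a projection map, resembling that of Bandyopadhyay-Sil \cite{BS}, to turn the question into one about rank one convexity and quasiconvexity.
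\end{abstract}

\section{Introduction}

The $G$-closure $G(U)$ of a set $U$ of materials is the set of effective tensors of all their mixtures. Its determination is a central problem of homogenization and optimal design (cf.\ Allaire \cite{Al}, Milton \cite{Mi}). The standard way to produce elements of $G(U)$ is to layer two materials, to layer the results again, and so on. This gives the lamination closure $L(U)\subset G(U)$, and it is a long-standing question when the two sets agree.

They agree for two isotropic conductors, even with prescribed volume fractions (Tartar \cite{Ta85}; cf.\ \cite{Al}), and for plane conducting polycrystals (Francfort-Milton \cite{FM87}). On the other hand, Milton \cite[Chapter 31]{Mi} turned \v{S}ver\'ak's example \cite{Sv} into a composite of seven phases, in three-dimensional elasticity, that no laminate can imitate. Grabovsky \cite{Gr} found a rotation invariant example for a system of several coupled fields. For the conductivity equation itself, the corrector of a laminate has nonnegative determinant (Briane-Nesi \cite{BN}), while that of a general composite in $\R^3$ need not (Briane-Milton-Nesi \cite{BMN}). This distinguishes the fields, but not the effective tensors. To our knowledge, no set with $G(U)\neq L(U)$ was known in conductivity or in plane elasticity; see \cite{BN,Mi,Mi21} for discussions of the problem. Our main theorem gives such sets. We write $U^{\rot}$ for the set of all rotated and reflected copies of the elements of $U$.

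\begin{theorem}\label{intro thm}
There are finite sets $U$ of symmetric positive definite tensors, arbitrarily close to the identity, such that
\begin{align*}
G(U)&\not\subset L(U) &&\text{in conductivity, in every dimension } n\geq3,\\
G(U)&\not\subset L(U^{\rot}) &&\text{in plane elasticity},\\
G(U)&\not\subset L(U^{\rot}) &&\text{in conductivity, in every dimension } n\geq6.
\end{align*}
In the first two cases, the effective tensor that laminates fail to reach is isotropic.
\end{theorem}

The method has a parallel in Bandyopadhyay-Sil \cite{BS}. They compare exterior and classical convexity by means of a linear projection that sends tensor products to exterior products and gradients to exterior derivatives. On square matrices, their projection retains the antisymmetric part. We use the projection $\pi$ that retains the trace-free symmetric part. It sends symmetric rank one matrices to the directions in which layering lowers the trace of the effective tensor most efficiently, and it sends Hessians to the microstructures that are equally efficient. Lemma \ref{transfer} shows that $G(U)\neq L(U)$ for some $U$ as soon as a function is convex along these directions and violates Jensen's inequality on these microstructures. Since $\pi$ discards the trace, the trace remains free to carry the graph of that function. This is why no constraint on volume fractions is needed.

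Several other ingredients have a history. The expansion at low contrast is that of Tartar \cite{Ta90}, and differential conditions for stability under lamination were studied by Francfort-Milton \cite{FM94}. Hessians occur as the optimal fields for the polycrystal bound of Avellaneda-Cherkaev-Lurie-Milton \cite{ACLM}; see Nesi-Milton \cite{NM}. Resonant plane waves are the mechanism of \cite{Sv} and of Milton's example. Ball-Currie-Olver \cite{BCO} observed that a determinant of higher derivatives can be affine along the wave cone without being a null Lagrangian. Recently, Agazzi-Bruno-Guerra-Pasqualotto \cite{ABGP} adapted \v{S}ver\'ak's example to symmetric $3\times3$ matrices (see also Gammer \cite{Ga}), and Conti-Dolzmann-Dondl \cite{CDD} obtained a frame-indifferent example. The functions needed here must in addition factor through $\pi$ and, in the last two cases of Theorem \ref{intro thm}, be invariant under rotations. We construct them directly.

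Section 2 contains the definitions and introduces the projection. In Section 3 we give the precise form of the main theorem and two consequences. Section 4 collects the algebraic facts about the projection, and Section 5 proves the lemma that passes from functions to composites. The three examples are built in Section 6. Notations are listed in Section 7.

\section{Preliminaries}

\subsection{Composites and laminates}

We treat two settings at once. Each consists of a Euclidean space $T$ of dimension $d\geq3$ and a unit vector $\nu(\xi)\in T$ for every $\xi\in\R^n\setminus\{0\}$.
\begin{itemize}
\item[\textbf{(C)}] \emph{Conductivity.} Here $n\geq3$, $T=\R^n$ and $\nu(\xi)=\xi/|\xi|$.
\item[\textbf{(E)}] \emph{Plane elasticity.} Here $n=2$, $T$ is the space of symmetric $2\times2$ matrices and $\nu(\xi)=\xi^\perp\otimes\xi^\perp/|\xi|^2$.
\end{itemize}
Let $\mathcal N$ be the compact set of all the $\nu(\xi)$, and put
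\[
\mathcal E=\bigl\{E\in L^2(\TT^n;T):\ \widehat E(0)=0,\ \ \widehat E(m)\in\mathbb C\,\nu(m)\text{ for all }m\in\Z^n\setminus\{0\}\bigr\}.
\]
In (C), this is the space of periodic gradients. In (E), it is the space of periodic divergence free stresses with mean zero. A \emph{material} is a symmetric positive definite endomorphism of $T$, namely a conductivity in (C) and a compliance in (E). The group $O(n)$ acts orthogonally on $T$, by $a\mapsto Qa$ in (C) and by $a\mapsto QaQ^T$ in (E). It therefore acts on endomorphisms of $T$ by conjugation.

\begin{definition}
Let $U$ be a compact set of materials.\smallskip

\textbf{(i)} A \emph{composite} of $U$ is a measurable map $\sigma:\TT^n\to U$. Its \emph{effective tensor} is the material $\sigma^*$ given by
\begin{equation}\label{cell}
\sigma^*a\cdot a=\min_{E\in\mathcal E}\int\sigma(a+E)\cdot(a+E),\qquad a\in T.
\end{equation}
The closure of the set of these tensors is $G(U)$.\smallskip

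\textbf{(ii)} Let $\sigma_0,\sigma_1$ be materials, $\theta\in[0,1]$ and $\nu=\nu(\xi)$. The \emph{simple laminate} with normal $\xi$ and fractions $1-\theta$, $\theta$ is
\begin{equation}\label{lam}
\sigma_\theta=(1-\theta)\sigma_0+\theta\sigma_1-\theta(1-\theta)\,
\frac{(\sigma_1-\sigma_0)\nu\otimes(\sigma_1-\sigma_0)\nu}{(\theta\sigma_0+(1-\theta)\sigma_1)\nu\cdot\nu}.
\end{equation}
A set is \emph{stable under lamination} if it contains all simple laminates of any two of its elements.\smallskip

\textbf{(iii)} A \emph{laminate} of $U$ is the result of finitely many operations \eqref{lam}, starting from elements of $U$. The smallest closed set that contains $U$ and is stable under lamination is $L(U)$.
\end{definition}

Formula \eqref{lam} is the usual one for the effective tensor of a layered medium (cf.\ \cite{Al,Mi}). We shall use the elementary bounds of Wiener: the effective tensor of a composite, or of a laminate, lies between the harmonic mean and the arithmetic mean of its phases, weighted by their volume fractions. In particular, every set $\{\alpha I\leq\sigma\leq\beta I\}$ with $\alpha>0$ is stable under lamination.

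\begin{proposition}\label{curve}
If $\sigma_0\neq\sigma_1$, the curve \eqref{lam} satisfies
\[
\sigma_\theta'\neq0\qquad\text{and}\qquad
\sigma_\theta''=2\,\frac{\sigma_\theta'\nu\otimes\sigma_\theta'\nu}{\sigma_\theta\nu\cdot\nu},
\]
where primes denote derivatives in $\theta$.
\end{proposition}

\begin{proof}
Set $\alpha=\sigma_0\nu\cdot\nu$, $\beta=\sigma_1\nu\cdot\nu$, $w=\theta\alpha+(1-\theta)\beta$ and $\varphi=\theta(1-\theta)/w$. Then
\[
\alpha+\theta(\beta-\alpha)-(\beta-\alpha)^2\varphi=\frac{\alpha\beta}{w},\qquad
1-(\beta-\alpha)\varphi'=\frac{\alpha\beta}{w^2},\qquad
\varphi''=-\frac{2\alpha\beta}{w^3}.
\]
The first identity is a direct computation. The others follow by differentiation if $\alpha\neq\beta$, and are clear if $\alpha=\beta$. With $v=(\sigma_1-\sigma_0)\nu$, we obtain
\[
\sigma_\theta\nu\cdot\nu=\frac{\alpha\beta}{w},\qquad
\sigma_\theta'\nu=\frac{\alpha\beta}{w^2}\,v,\qquad
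\sigma_\theta''=\frac{2\alpha\beta}{w^3}\,v\otimes v .
\]
This gives the equation. It also gives $\sigma_\theta'\neq0$ when $v\neq0$. When $v=0$, we have $\sigma_\theta'=\sigma_1-\sigma_0\neq0$.
\end{proof}

\subsection{The projection map}

\begin{definition}[Projection map]
Let $V$ be the space of symmetric trace-free endomorphisms of $T$. For an endomorphism $F$ of $T$, we put
\[
\pi(F)=\frac{F+F^T}{2}-\frac{\tr F}{d}\,I\in V .
\]
The \emph{wave cone} is $\Lambda=\{s\,\pi(\nu\otimes\nu):s\in\R,\ \nu\in\mathcal N\}$.
\end{definition}

The map $\pi$ is the orthogonal projection onto $V$. It commutes with the action of $O(n)$, and $\Lambda$ is invariant under this action.

\begin{definition}
\textbf{(i)} A function on an open subset of $V$ is \emph{$\Lambda$-convex} if it is convex on every segment in that set whose direction lies in $\Lambda$.\smallskip

\textbf{(ii)} A field $S\in L^\infty(\TT^n;V)$ is \emph{admissible} if
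\[
\widehat S(m)\in\mathbb C\,\pi(\nu(m)\otimes\nu(m))\qquad\text{for all }m\in\Z^n\setminus\{0\}.
\]
\end{definition}

\begin{remark}
In (C), a function $h$ on $V$ is $\Lambda$-convex exactly when $h\circ\pi$ is rank one convex on symmetric matrices. The admissible fields are the bounded fields $\bar S+\pi(\nabla^2u)$ with $u\in W^{2,2}(\TT^n)$. Jensen's inequality for $h$ on admissible fields thus expresses the quasiconvexity of $h\circ\pi$ on Hessians. These are the counterparts of the first two equivalences of \cite{BS}.
\end{remark}

\section{Main theorem and consequences}

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $c>1$. In each of the following cases there are a set $U$ of materials, all between $c^{-1}I$ and $cI$, and a composite $\sigma$ of $U$ with the stated properties.\smallskip

\textbf{(i)} In (C), for every $n\geq3$: the set $U$ has at most $15$ elements, $\sigma^*$ is a multiple of $I$, and $\sigma^*\notin L(U)$. Moreover, there is $c_0>0$ such that every laminate $\tau$ of $U$ with the same volume fractions as $\sigma$ satisfies
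\[
\tr\tau\geq\tr\sigma^*+c_0 .
\]

\textbf{(ii)} In (E): the set $U$ has at most $7$ elements, $\sigma^*$ is a multiple of $I$, and $\sigma^*\notin L(U^{\rot})$.\smallskip

\textbf{(iii)} In (C), for every $n\geq6$: the set $U$ has at most $31$ elements and $\sigma^*\notin L(U^{\rot})$.
\end{theorem}

\begin{remark}
\textbf{(i)} The composites have a single length scale. Their interfaces are parallel to four, three and five hyperplanes respectively.\smallskip

\textbf{(ii)} The phases are anisotropic, and the theorem says nothing about mixtures of isotropic phases. It also leaves undecided conductivity with free rotations for $3\leq n\leq5$, and conductivity with fixed orientations for $n=2$.
\end{remark}

\subsection{Stable sets and optimal design}

\begin{corollary}
In (C) and in (E), there are compact sets of materials that are stable under lamination but not under homogenization. In (E), and in (C) with $n\geq6$, they can be chosen invariant under $O(n)$.
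\end{corollary}

\begin{proof}
Take $L(U)$ or $L(U^{\rot})$ from Theorem \ref{main}. The latter set is invariant, because a rotated laminate is a laminate of the rotated phases.
\end{proof}

For two well-ordered phases, sums of energies are minimized by laminates (Avellaneda \cite{Av}; cf.\ \cite{Al}). This fails for multiphase conductors.

\begin{corollary}
Let $n\geq3$. There are finitely many conductors and volume fractions for which the infimum of $\sum_{i=1}^n\sigma^*e_i\cdot e_i$ over composites is strictly smaller than the infimum over laminates.
\end{corollary}

\begin{proof}
The sum is the trace, so this follows from Theorem \ref{main}(i).
\end{proof}

\section{Algebraic properties of the projection}

We write $\kappa=(d-1)/d$. The first property is the algebraic inequality behind the refined Kato inequality for harmonic functions. Its equality case requires $d\geq3$.

\begin{proposition}\label{kato}
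Let $\nu\in T$ be a unit vector and $Y\in V$. Then $|\pi(\nu\otimes\nu)|^2=\kappa$ and
\[
|Y\nu|^2\leq\kappa|Y|^2,
\]
with equality if and only if $Y$ is a multiple of $\pi(\nu\otimes\nu)$.
\end{proposition}

\begin{proof}
For a unit vector $a$ we have $Y\nu\cdot a=\langle Y;\pi(a\otimes\nu)\rangle$ and
\[
|\pi(a\otimes\nu)|^2=\frac12+\Bigl(\frac12-\frac1d\Bigr)(a\cdot\nu)^2\leq\kappa,
\]
with equality only for $a=\pm\nu$. Choose $a$ with $Y\nu\cdot a=|Y\nu|$ and apply the Cauchy-Schwarz inequality. This gives the bound and the necessity of the condition for equality. Sufficiency follows from $\pi(\nu\otimes\nu)\nu=\kappa\nu$.
\end{proof}

The next two properties show that certain functions of $\nu\otimes\nu$ survive the loss of the trace.

\begin{proposition}\label{descend}
In (C), let $P$ be a sum of squares of quadratic forms on $\R^n$. There is a quadratic form $q$ on $V$ such that $q(\pi(\xi\otimes\xi))=P(\xi)$ for all $\xi\in\R^n$.
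\end{proposition}

\begin{proof}
It suffices to treat $P(\xi)=(A\xi\cdot\xi)^2$ with $A$ symmetric. For $Y=\pi(\xi\otimes\xi)$ we have
\[
A\xi\cdot\xi=\langle A;Y\rangle+\frac{\tr A}{n}|\xi|^2,\qquad
\pi(Y^2)=\frac{n-2}{n}|\xi|^2\,Y,\qquad |Y|^2=\kappa|\xi|^4 .
\]
Hence we may take
\[
q(Y)=\langle A;Y\rangle^2+\frac{2\tr A}{n-2}\langle A;\pi(Y^2)\rangle+\frac{(\tr A)^2}{\kappa n^2}|Y|^2,
\]
which is quadratic in $Y$.
\end{proof}

\begin{proposition}\label{lift}
In (E), there is a linear map $\iota$ from $V$ to the symmetric endomorphisms of $T$ that commutes with the action of $O(2)$ and satisfies
\[
\iota(\pi(\nu\otimes\nu))=\nu\otimes\nu\qquad\text{for all }\nu\in\mathcal N .
\]
\end{proposition}

\begin{proof}
Let $W$ be the span of the $\nu\otimes\nu$, $\nu\in\mathcal N$. It is invariant under $O(2)$. For $\nu=\eta\otimes\eta$, the entries of $\nu\otimes\nu$ are nonzero multiples of the five monomials of degree four in $\eta$, each of which occurs. Thus $\dim W=5=\dim V$.

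Put $b=e_1\otimes e_2+e_2\otimes e_1$. The generators of $W$, and hence all $A\in W$, satisfy
\[
4\,A(e_1\otimes e_1)\cdot(e_2\otimes e_2)=Ab\cdot b .
\]
The identity does not, so $I\notin W$. Therefore $\pi:W\to V$ is injective, hence bijective, and $\iota$ is its inverse.
\end{proof}

We finally describe the admissible fields that will be used.

\begin{proposition}[Resonant waves]\label{waves}
Let $\ell\geq3$, and let $m_1,\ldots,m_\ell\in\Z^n$ have sum zero, any $\ell-1$ of them being linearly independent. Let $\chi$ be the $1$-periodic function that equals $1$ on $(0,1/\ell)$ and $0$ on $[1/\ell,1]$. Set
\[
r_j(x)=\chi(m_j\cdot x)-\frac1\ell,\qquad Z_j=\pi(\nu(m_j)\otimes\nu(m_j)),\qquad S=\sum_{j=1}^\ell r_jZ_j .
\]
Then $S$ is admissible, has mean zero and takes at most $2^\ell-1$ values. Moreover,
\begin{equation}\label{resonance}
\int r_1\cdots r_\ell=-\ell^{-\ell},
\end{equation}
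and $\int q(S)=0$ for every quadratic form $q$ on $V$ that vanishes at $Z_1,\ldots,Z_\ell$.
\end{proposition}

\begin{proof}
The Fourier coefficients of $r_j$ are supported on the nonzero multiples of $m_j$. So $S$ is admissible and has mean zero.

If $J$ is a nonempty proper subset of $\{1,\ldots,\ell\}$, then $x\mapsto(m_j\cdot x)_{j\in J}$ is a surjective homomorphism of tori. It preserves measure, and so $\int\prod_{j\in J}r_j=0$. In particular, $\int q(S)=\sum_jq(Z_j)\int r_j^2$ for every quadratic form $q$.

The numbers $m_j\cdot x$ add up to zero, so their fractional parts cannot all lie in $(0,1/\ell)$. Hence $\prod_j(r_j+1/\ell)=0$ everywhere. This bounds the number of values of $S$. Expanding the product and integrating gives \eqref{resonance}.
\end{proof}

\section{The transfer lemma}

Given $\eps>0$, every symmetric endomorphism $\sigma$ of $T$ can be written uniquely as
\begin{equation}\label{coords}
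\sigma=I+\eps X+\eps^2\frac td\,I,\qquad X=X(\sigma)\in V,\quad t=t(\sigma)\in\R .
\end{equation}
Explicitly, $X=\pi(\sigma)/\eps$ and $t=(\tr\sigma-d)/\eps^2$.

\begin{lemma}\label{transfer}
Let $h$ be continuous and $\Lambda$-convex on an open ball of $V$ centred at the origin. Let $S$ be an admissible field with finitely many values, all in this ball, such that
\begin{equation}\label{jensen}
\int h(S)<h(\bar S).
\end{equation}
Then there are a smooth function $H:V\to\R$ and constants $\rho,c_1>0$ such that the following holds for all small $\eps>0$.\smallskip

\textbf{(i)} The closed set
\[
\mathcal K_\eps=\bigl\{\sigma:\ (1-\rho\eps)I\leq\sigma\leq(1+\rho\eps)I,\ \ t(\sigma)\geq H(X(\sigma))\bigr\}
\]
is stable under lamination. If $h$ is invariant under $O(n)$, so is $\mathcal K_\eps$.\smallskip

\textbf{(ii)} There is a composite $\sigma$ of $\mathcal K_\eps$, with no more values than $S$, such that
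\[
X(\sigma^*)=\bar S\qquad\text{and}\qquad t(\sigma^*)\leq H(\bar S)-c_1 .
\]
In particular, $\sigma^*\notin\mathcal K_\eps$.
\end{lemma}

The function $H$ will be $\kappa|X|^2$ plus a small multiple of $h$. The quadratic term alone is the second order form of the bound of \cite{ACLM}, and it holds for all composites. A laminate can come close to equality only by moving in directions near $\Lambda$, and in those directions $h$ is convex. An admissible field reaches equality too, but by \eqref{jensen} it gains from $h$.

Here and in Section 6 we use the following observation.
\begin{itemize}
\item[$(\ast)$] If $A,B$ are continuous on a compact set, $A\geq0$, and $B>0$ wherever $A=0$, then $A+\delta B>0$ for all small $\delta>0$.
\end{itemize}
Indeed, $A$ is bounded away from zero on the compact set $\{B\leq0\}$.\medskip

\begin{proof}
\emph{Step 1: regularization of $h$.} Let $R_0=\max|S|$, and let $R_1>R_0$ be smaller than the radius of the ball. The function
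\[
k(X)=M(|X|-R_0)+\min_{|Y|\leq R_1}h(Y)
\]
is convex for $M>0$. It is at most $h$ on $\{|X|\leq R_0\}$, and for large $M$ it exceeds $h$ on $\{|X|=R_1\}$. Replace $h$ by $\max\{h,k\}$ on $\{|X|\leq R_1\}$, and by $k$ elsewhere. Convexity along a line is a local property, so the new function is $\Lambda$-convex on $V$. Next, mollify it with a radial kernel and add $\eta|X|^2$. If the support of the kernel and $\eta>0$ are small, \eqref{jensen} persists. These operations also preserve invariance under $O(n)$. We may therefore assume that $h$ is smooth on $V$ and that
\begin{equation}\label{strict}
D^2h(X)[Y,Y]>0\qquad\text{for all }X\in V,\ Y\in\Lambda\setminus\{0\}.
\end{equation}

\emph{Step 2: choice of $H$.} Put $\rho=R_0+1$. Apply $(\ast)$ on the set of $(X,Y,\nu)\in V\times V\times\mathcal N$ with $|X|\leq\rho\sqrt d$ and $|Y|=1$, taking
\[
A=2\kappa-2|Y\nu|^2,\qquad B=D^2h(X)[Y,Y].
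\]
The hypotheses hold by Proposition \ref{kato} and \eqref{strict}. We obtain $\delta,\gamma>0$ such that $H(X)=\kappa|X|^2+\delta h(X)$ satisfies
\begin{equation}\label{H}
D^2H(X)[Y,Y]-2|Y\nu|^2\geq\gamma|Y|^2
\end{equation}
whenever $|X|\leq\rho\sqrt d$, $Y\in V$ and $\nu\in\mathcal N$. The function $H$ is now fixed, and the constants in the error terms below do not depend on $\eps$.\smallskip

\emph{Step 3: proof of (i).} The statement about invariance is clear. Let $\sigma_0\neq\sigma_1$ belong to $\mathcal K_\eps$, and let $X(\theta),t(\theta)$ be the coordinates \eqref{coords} of the curve \eqref{lam}. By the Wiener bounds, $\sigma_\theta$ lies between $(1-\rho\eps)I$ and $(1+\rho\eps)I$. Hence $|X(\theta)|\leq\rho\sqrt d$ and $\sigma_\theta\nu\cdot\nu=1+O(\eps)$.

The function $\psi=H(X)-t$ is nonpositive at $\theta=0$ and $\theta=1$. Suppose that it is positive somewhere, and consider an interior maximum point. There $t'=\langle\nabla H(X);X'\rangle$, so that
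\[
\sigma_\theta'=\eps\bigl(X'+O(\eps|X'|)\bigr).
\]
By Proposition \ref{curve}, $X'\neq0$ and
\[
\sigma_\theta''=2\eps^2\bigl(X'\nu\otimes X'\nu+O(\eps|X'|^2)\bigr).
\]
Taking the trace and the projection, we find
\[
t''=2|X'\nu|^2+O(\eps|X'|^2),\qquad X''=O(\eps|X'|^2).
\]
With \eqref{H}, this yields
\[
\psi''=D^2H(X)[X',X']+\langle\nabla H(X);X''\rangle-t''\geq(\gamma-O(\eps))|X'|^2 .
\]
The right hand side is positive once $\eps$ is below a threshold that does not depend on $\sigma_0,\sigma_1,\nu$. This is impossible at a maximum. Thus $\psi\leq0$, which proves (i).\smallskip

\emph{Step 4: expansion of the effective tensor.} Let $\Gamma$ be the orthogonal projection of $L^2(\TT^n;T)$ onto $\mathcal E$. Consider a composite $\sigma=I+A$ with $\|A\|_\infty=O(\eps)$, and let $|a|=1$. The minimizer in \eqref{cell} satisfies $\Gamma(\sigma(a+E))=0$, that is, $E=-\Gamma(A(a+E))$. It follows that $E=O(\eps)$, and then that $E=-\Gamma(Aa)+O(\eps^2)$, in $L^2$. Therefore
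\begin{equation}\label{expansion}
\sigma^*a\cdot a=\int\sigma(a+E)\cdot a=1+\bar Aa\cdot a-\|\Gamma(Aa)\|_{L^2}^2+O(\eps^3).
\end{equation}
Define a symmetric endomorphism $\Theta$ of $T$ by $\Theta a\cdot a=\|\Gamma(Sa)\|_{L^2}^2$. By Parseval's identity, the admissibility of $S$ and Proposition \ref{kato},
\begin{equation}\label{trace}
\tr\Theta=\sum_{m\neq0}|\widehat S(m)\nu(m)|^2=\kappa\sum_{m\neq0}|\widehat S(m)|^2=\kappa\Bigl(\int|S|^2-|\bar S|^2\Bigr).
\end{equation}

\emph{Step 5: proof of (ii).} For $Y$ in the ball $\mathcal B=\{Y\in V:|Y|\leq|\pi(\Theta)|+1\}$, put
\[
\sigma_Y(x)=I+\eps\bigl(S(x)+\eps Y\bigr)+\eps^2\,\frac{H(S(x)+\eps Y)}{d}\,I .
\]
For small $\eps$, this is a composite of $\mathcal K_\eps$ with no more values than $S$. By \eqref{expansion}, uniformly in $Y\in\mathcal B$,
\[
X(\sigma_Y^*)=\bar S+\eps\bigl(Y-\pi(\Theta)\bigr)+O(\eps^2),\qquad
t(\sigma_Y^*)=\int H(S)-\tr\Theta+O(\eps).
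\]
By \eqref{cell}, $\sigma_Y^*$ depends continuously on $Y$. Hence
\[
Y\longmapsto Y-\frac{X(\sigma_Y^*)-\bar S}{\eps}=\pi(\Theta)+O(\eps)
\]
is a continuous map of $\mathcal B$ into itself when $\eps$ is small. Brouwer's theorem gives $Y\in\mathcal B$ with $X(\sigma_Y^*)=\bar S$. For this $Y$, \eqref{trace} gives
\[
t(\sigma_Y^*)=\kappa|\bar S|^2+\delta\int h(S)+O(\eps)
=H(\bar S)-\delta\Bigl(h(\bar S)-\int h(S)\Bigr)+O(\eps).
\]
Assertion (ii) follows, with $c_1=\frac\delta2\bigl(h(\bar S)-\int h(S)\bigr)$.
\end{proof}

\section{Proof of the main theorem}

Suppose that $h$ and $S$ satisfy the hypotheses of Lemma \ref{transfer}. Take $\eps$ small, and let $U$ be the set of values of the resulting composite $\sigma$. The elements of $U$ lie between $c^{-1}I$ and $cI$. Since $L(U)\subset\mathcal K_\eps$, we have $\sigma^*\notin L(U)$. If $h$ is invariant under $O(n)$, then $L(U^{\rot})\subset\mathcal K_\eps$ as well. If $\bar S=0$, then $\sigma^*$ is a multiple of $I$. It remains to construct $h$ and $S$ in each case, and to prove the trace inequality in (i).\medskip

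\begin{proof}[Proof of Theorem \ref{main}]
\textbf{(i)} We apply Proposition \ref{waves} with $\ell=4$ and
\[
m_1=e_1,\quad m_2=e_2,\quad m_3=e_1+e_2+e_3,\quad m_4=-(2e_1+2e_2+e_3).
\]
The matrices $Z_1,\ldots,Z_4$ are linearly independent. Indeed, suppose that $\sum_j\alpha_j\,m_j\otimes m_j=\alpha I$. The entries $(1,2)$ and $(1,3)$ give $\alpha_3+4\alpha_4=\alpha_3+2\alpha_4=0$, so $\alpha_3=\alpha_4=0$. The entry $(3,3)$ then gives $\alpha=0$, and hence $\alpha_1=\alpha_2=0$. We can thus choose linear functionals $f_1,\ldots,f_4$ on $V$ with $f_j(Z_k)=\delta_{jk}$.

Consider the quartic form
\[
P(\xi)=\xi_3^2(\xi_1-\xi_2)^2+(\xi_1\xi_2-3\xi_1\xi_3+2\xi_3^2)^2+\sum_{i\geq4}\xi_i^4 .
\]
At a zero of $P$ we have $\xi_i=0$ for $i\geq4$, and either
\[
\xi_3=\xi_1\xi_2=0\qquad\text{or}\qquad \xi_1-\xi_2=(\xi_1-\xi_3)(\xi_1-2\xi_3)=0 .
\]
So $P$ vanishes exactly on the four lines $\R m_j$. By Proposition \ref{descend}, there is a quadratic form $q$ on $V$ that is nonnegative on $\Lambda$ and whose zeros in $\Lambda$ are exactly the multiples of the $Z_j$.

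Choose $\eta>0$ with $\eta\int|S|^2<4^{-4}$, and set
\[
p(X)=f_1(X)f_2(X)f_3(X)f_4(X)+\eta|X|^2,\qquad h=q+\delta p .
\]
The product of the $f_j$ is affine in each direction $Z_k$, so $D^2p(X)[Z_k,Z_k]>0$ for all $X$. Fix $R>\max|S|$, and apply $(\ast)$ to $2q(Y)$ and $D^2p(X)[Y,Y]$ on the set $|X|\leq R$, $Y\in\Lambda$, $|Y|=1$. For small $\delta>0$, it shows that $h$ is $\Lambda$-convex on $\{|X|<R\}$. By Proposition \ref{waves},
\[
\int h(S)=\delta\Bigl(-4^{-4}+\eta\int|S|^2\Bigr)<0=h(0).
\]
Thus Lemma \ref{transfer} applies, with $\bar S=0$ and at most $15$ values.

Now let $\tau$ be a laminate of $U$ with the same volume fractions as $\sigma$. Both $\tau$ and $\sigma^*$ lie between the harmonic mean and the arithmetic mean of $\sigma$, and these means differ by $O(\eps^2)$. Hence $X(\tau)=O(\eps)$, uniformly in $\tau$. As $\tau\in\mathcal K_\eps$,
\[
t(\tau)\geq H(0)-O(\eps)\geq t(\sigma^*)+c_1-O(\eps).
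\]
For small $\eps$, this gives the trace inequality with $c_0=c_1\eps^2/2$.\smallskip

\textbf{(ii)} We apply Proposition \ref{waves} with $\ell=3$ and $m_1=e_1$, $m_2=e_2$, $m_3=-e_1-e_2$. With $\iota$ from Proposition \ref{lift}, put
\[
h(X)=\det\iota(X),
\]
the determinant being that of an endomorphism of the three-dimensional space $T$. This function is invariant under $O(2)$. It is affine in the directions of $\Lambda$, because $\iota$ maps $\Lambda$ to endomorphisms of rank at most one.

The elements $\nu_j=\nu(m_j)$ form a basis of $T$, so their Gram determinant $g$ is positive. We have
\[
h(S)=\det\Bigl(\sum_{j=1}^3r_j\,\nu_j\otimes\nu_j\Bigr)=g\,r_1r_2r_3 .
\]
By \eqref{resonance}, $\int h(S)=-g/27<0=h(0)$. Thus Lemma \ref{transfer} applies, with $\bar S=0$ and at most $7$ values.\smallskip

\textbf{(iii)} Let $n\geq6$. We construct $h$ as a function of the eigenvalues, first near one orbit of $O(n)$ and then on all of $V$.\smallskip

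\emph{Step 1: a copositive form.} With indices modulo $5$ in the first sum, let
\[
C(u)=\sum_{i=1}^5\bigl(u_i^2-2u_iu_{i+1}+4u_iu_{i+2}\bigr)+3\sum_{i=6}^nu_i^2,\qquad u\in\R^n .
\]
We claim that $C\geq0$ on $[0,\infty)^n$, and that its zeros there are exactly the nonnegative multiples of $e_j+e_{j+1}$, $j$ modulo $5$. The form of Horn (cf.\ \cite{HN}) satisfies
\begin{multline*}
\sum_{i=1}^5\bigl(u_i^2-2u_iu_{i+1}+2u_iu_{i+2}\bigr)\\
=(u_1-u_2+u_3+u_4-u_5)^2+4u_2u_4+4u_3(u_5-u_4).
\end{multline*}
It is nonnegative on $[0,\infty)^5$, since by cyclic symmetry we may assume $u_4\leq u_5$. The form $C$ exceeds it by $2\sum_{i\leq5}u_iu_{i+2}+3\sum_{i\geq6}u_i^2$. So $C\geq0$ on $[0,\infty)^n$, and a zero is supported on a pair $\{j,j+1\}$. On such a pair $C(u)=(u_j-u_{j+1})^2$, and the claim follows.

Put $b=3/(n-1)$ and
\[
q(Y)=b|Y|^2+C(\diag Y),\qquad Y\in V .
\]
Let $|\xi|=1$, $u=(\xi_1^2,\ldots,\xi_n^2)$ and $Y=\pi(\xi\otimes\xi)$. Then $b|Y|^2=3/n$ and $\diag Y=u-\frac1n\mathbf 1$. All row sums of the symmetric matrix of $C$ equal $3$, and so $C(u)=C(\diag Y)+3/n$. Therefore
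\begin{equation}\label{qC}
q(\pi(\xi\otimes\xi))=C(\xi_1^2,\ldots,\xi_n^2)\geq0 .
\end{equation}

\emph{Step 2: the waves.} Apply Proposition \ref{waves} with $\ell=5$ and $m_j=e_j-e_{j+1}$, $j$ modulo $5$, and call the resulting field $S_1$. Put
\[
z_j=\diag Z_j=\tfrac12(e_j+e_{j+1})-\tfrac1n\mathbf 1 .
\]
By Step 1, $q(Z_j)=0$. Moreover, if $Y\in\Lambda\setminus\{0\}$ and $q(Y)=0$, then $\diag Y$ is a nonzero multiple of some $z_j$.

The $z_j$ are linearly independent. Indeed, if $\sum_j\alpha_jz_j=0$, the sixth coordinate gives $\sum_j\alpha_j=0$. The first five then give $\alpha_{j-1}+\alpha_j=0$ for all $j$, which forces $\alpha_j=0$ because the cycle is odd. Choose linear functionals $f_j$ on $\R^n$ with $f_j(z_k)=\delta_{jk}$, and set
\[
p(y)=f_1(y)\cdots f_5(y)+\eta|y|^2 .
\]
By \eqref{resonance}, we can fix $\eta>0$ so small that
\begin{equation}\label{pneg}
\int p(\diag S_1)<0 .
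\end{equation}
Note also that $D^2p(y)[z_j,z_j]>0$ for all $y$ and $j$.\smallskip

\emph{Step 3: the function near an orbit.} Let $w_i=\frac{n+1}2-i$, and let $X_0\in V$ be the diagonal matrix with entries $w_i$. For $X\in V$ with eigenvalues $\lambda_1\geq\cdots\geq\lambda_n$, set
\[
y(X)=(\lambda_i-w_i)_{i=1}^n .
\]
This map is invariant under $O(n)$, and it is smooth where $|y|$ is small. At a diagonal matrix with strictly decreasing entries, its derivative in the direction $Y$ is $\diag Y$. On vectors whose coordinates have sum zero, we use the norm
\[
\|y\|=\sum_{k=1}^{n-1}|y_1+\cdots+y_k| .
\]
Fix $R>4\max\|\diag S_1\|$. For parameters $\delta,s>0$, define
\[
h_0(X)=b\bigl(|X|^2-|X_0|^2\bigr)+C(y(X)),\qquad
h_1(X)=h_0(X)+\delta s^2\,p\bigl(y(X)/s\bigr),
\]
and let $\mathcal O_s=\{X\in V:\|y(X)\|\leq Rs\}$. Since $y(X_0)=0$, we have $D^2h_0(X_0)[Y,Y]=2q(Y)$. Hence, at a diagonal $X\in\mathcal O_s$ with decreasing entries,
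\[
D^2h_1(X)[Y,Y]=2q(Y)+\delta\,D^2p\bigl(y(X)/s\bigr)[\diag Y,\diag Y]+O(s|Y|^2)
\]
as $s\to0$. Apply $(\ast)$ to $2q(Y)$ and $D^2p(z)[\diag Y,\diag Y]$ on the set $\|z\|\leq R$, $Y\in\Lambda$, $|Y|=1$. Its hypotheses hold by \eqref{qC} and Step 2. We may therefore fix $\delta>0$ such that $D^2h_1(X)[Y,Y]>0$ for all $Y\in\Lambda\setminus\{0\}$ and all such $X$, whenever $s$ is small. Both $h_1$ and $\Lambda$ are invariant under $O(n)$, so $h_1$ is $\Lambda$-convex in the interior of $\mathcal O_s$.\smallskip

\emph{Step 4: extension to $V$.} Write $\Sigma_k=y_1+\cdots+y_k$, with $y=y(X)$. The sum of the $k$ largest eigenvalues is a convex function of $X$. Hence
\[
h_2(X)=4b\sum_{k=1}^{n-1}\max\{\Sigma_k,0\}-bRs
\]
is convex and invariant on $V$. We have $|X|^2-|X_0|^2=2w\cdot y+|y|^2$, and summation by parts gives $w\cdot y=\sum_{k<n}\Sigma_k$. Thus, on $\mathcal O_s$,
\[
h_1=2b\sum_{k=1}^{n-1}\Sigma_k+O(s^2),\qquad
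h_1-h_2=b\bigl(Rs-2\|y\|\bigr)+O(s^2).
\]
For small $s$, it follows that $h_1<h_2$ where $\|y\|=Rs$, and that $h_1>h_2$ where $\|y\|\leq Rs/4$. Define
\[
h=\max\{h_1,h_2\}\ \text{ on }\mathcal O_s,\qquad h=h_2\ \text{ on }V\setminus\mathcal O_s .
\]
This function is continuous, invariant under $O(n)$ and $\Lambda$-convex on $V$. It equals $h_1$ where $\|y\|\leq Rs/4$.\smallskip

\emph{Step 5: failure of Jensen's inequality.} The field $S=X_0+sS_1$ is admissible, has mean $X_0$ and takes at most $31$ values. As $y(S)=s\diag S_1+O(s^2)$, our choice of $R$ gives $h(S)=h_1(S)$ for small $s$. Also $h(X_0)=h_1(X_0)=0$. By Taylor's formula and Proposition \ref{waves},
\[
\int h_0(S)=s^2\int q(S_1)+O(s^3)=O(s^3).
\]
Consequently, by \eqref{pneg},
\[
\int h(S)=\delta s^2\int p(\diag S_1)+O(s^3)<0=h(X_0)
\]
for small $s$. We fix such an $s$ and apply Lemma \ref{transfer}. This proves (iii) and completes the proof of Theorem \ref{main}, and with it that of Theorem \ref{intro thm}.
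\end{proof}

\section{Notations}

\begin{enumerate}
\item The vectors $e_1,\ldots,e_n$ form the standard basis of $\R^n$, and $\mathbf 1=e_1+\cdots+e_n$. For $\xi\in\R^2$, we put $\xi^\perp=(-\xi_2,\xi_1)$.

\item The scalar product of $T$ is written $a\cdot b$. In (E), it is $\tr(ab)$. For $a,b\in T$, the endomorphism $a\otimes b$ sends $v$ to $(b\cdot v)a$. The identity of $T$ is $I$.

\item Endomorphisms of $T$ carry the scalar product $\langle A;B\rangle=\tr(A^TB)$ and the associated norm $|A|$. Inequalities between symmetric endomorphisms are inequalities between quadratic forms. In (C), $\diag Y\in\R^n$ is the vector of diagonal entries of $Y$.

\item The torus is $\TT^n=\R^n/\Z^n$, and all integrals are taken over $\TT^n$. We write
\[
\widehat S(m)=\int S(x)\,e^{-2\pi i\,m\cdot x}\,dx,\qquad \bar S=\widehat S(0).
\]
In this exponential only, $\pi$ denotes the number. Norms of Fourier coefficients are Hermitian norms.

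\item The second derivative of $h$ at $X$ in the direction $Y$ is $D^2h(X)[Y,Y]$.
\end{enumerate}

\end{document}
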